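\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lms}{Lemma}[section]
\newtheorem{cors}{Corollary}[section]
\newtheorem{props}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Homotopy type and classification]{Homotopy type and the classification\\ of simple nuclear C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every stably finite classifiable C$^*$-algebra is homotopy equivalent to a simple, unital, nuclear C$^*$-algebra $A$ of stable rank one which does not absorb the Jiang-Su algebra $\Z$. The algebras $A$ and $A\otimes\Z$ are homotopy equivalent and have the same Elliott invariant, real rank and stable rank, but they are not isomorphic. This removes the continuity hypothesis from Toms's theorem on homotopy invariant functors, and places a counterexample to Elliott's conjecture in the homotopy type of each such classifiable algebra. Adding the Cuntz semigroup does not restore classification: we construct a simple unital AH algebra which is homotopy equivalent, but not isomorphic, to its opposite.
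\end{abstract}

\maketitle

\section{Introduction}

Call a C$^*$-algebra \emph{classifiable} if it is simple, separable, unital, nuclear and $\Z$-stable, and satisfies the Universal Coefficient Theorem (UCT). Such an algebra is determined by its Elliott invariant (\cite{GLN}, \cite{EGLN}, \cite{TWW}; see also \cite{CGSTW}). The hypothesis of $\Z$-stability was forced on the theory by examples of R{\o}rdam (\cite{R3}) and Toms, which grew out of Villadsen's constructions (\cite{V1}, \cite{V2}). In \cite{T1}, Toms found a simple AH algebra $A$ which is not isomorphic to its tensor product with any UHF algebra $\mathcal U$, although $A$ and $A\otimes\mathcal U$ agree on the Elliott invariant, the real and stable ranks, Hausdorffized algebraic $\K_1$, and those homotopy invariant functors \emph{which commute with countable inductive limits}. The two algebras are told apart by the Cuntz semigroup.

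The continuity restriction is there because Toms proves a shape equivalence. Shape is much coarser than homotopy type, and the restriction excludes such basic invariants as the set of homotopy classes of $*$-homomorphisms from a general C$^*$-algebra. Homotopy type itself can be a very strong invariant. Schafhauser has shown, without the UCT, that it is complete for simple, separable, unital, nuclear, $\Z$-stable algebras with a unique trace, and for those of real rank zero (\cite{S}). It is therefore natural to ask whether homotopy type supplies what the Elliott invariant lacks, either alone or with the help of the Cuntz semigroup.

The later counterexamples known to us do not settle this. The uncountable families of \cite{T2} and \cite{HP} concern the Elliott invariant and the radius of comparison, and their members have different Cuntz semigroups. Moradi has recently constructed a simple AH algebra which is not isomorphic to its opposite, so that the Elliott invariant and the Cuntz semigroup together are incomplete (\cite{M}). His algebra has no non-zero $*$-homomorphism to its opposite, however, so homotopy type does distinguish the two.

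We answer both forms of the question negatively. Let $\mathcal G$ consist of
\begin{enumerate}
\item[$\bullet$] every homotopy invariant functor on C$^*$-algebras, continuous or not;
\item[$\bullet$] the real rank and the stable rank;
\item[$\bullet$] the Hausdorffized algebraic $\K_1$-group;
\item[$\bullet$] the Elliott invariant.
\end{enumerate}
Write $\mathcal Q$ for the universal UHF algebra.

\begin{theorem}\label{main}
Let $B$ be any stably finite classifiable C$^*$-algebra. There is a simple, separable, unital, approximately subhomogeneous C$^*$-algebra $A$, of stable rank one and real rank one, such that:
\begin{enumerate}
\item[(i)] there is a unital embedding $B\to A$ which is a homotopy equivalence;
\item[(ii)] the map $a\mapsto a\otimes1$ from $A$ to $A\otimes\Z$ is a homotopy equivalence, and $F(A)\cong F(A\otimes\Z)$ for every $F\in\mathcal G$;
\item[(iii)] the Cuntz semigroup of $A$ is not almost unperforated, and so $A\not\cong A\otimes\Z$.
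\end{enumerate}
If $B\cong B\otimes\mathcal Q$, then (ii) and (iii) also hold with any UHF algebra in place of $\Z$.
\end{theorem}

\begin{theorem}\label{second}
There is a simple, separable, unital AH algebra $A$ which is homotopy equivalent, but not isomorphic, to $A^{\op}$. In particular, there are non-isomorphic simple unital AH algebras which agree on every $F\in\mathcal G$ and on the Cuntz semigroup with the class of the unit.
\end{theorem}

The range of $B$ in Theorem \ref{main} is as large as it can be for unital stably finite algebras in the UCT class, since an algebra satisfying (ii) has the homotopy type of the classifiable algebra $A\otimes\Z$. We single out two cases.

\begin{cors}
The Jiang-Su algebra and the CAR algebra are each homotopy equivalent to a simple, separable, unital, nuclear C$^*$-algebra of stable rank one which is not $\Z$-stable.
\end{cors}

Our method also shows that the algebra of \cite{T1} is itself homotopy equivalent to $\mathcal Q$ and to its tensor product with every UHF algebra (Proposition \ref{toms}).

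The main difficulty is to carry a homotopy to a simple inductive limit. The building blocks can be contracted, but the contractions cannot commute with the part of the connecting maps which makes the limit simple. We arrange that the error made at one stage is absorbed, continuously in the homotopy parameter, by the part inserted for simplicity at the preceding stage. The absorption is a stable uniqueness argument of the kind developed by Dadarlat and by Dadarlat and Eilers (\cite{D1}, \cite{D2}, \cite{DE}). Elliott, Li and Niu used point evaluations in a related way to classify certain Villadsen algebras (\cite{ELN1}). The Chern class obstruction in Theorem \ref{main} is that of \cite{V1} and \cite{T1}, and the stable rank computation adapts R{\o}rdam's use of nilpotents (\cite{R1}; compare \cite{EHT}). Theorem \ref{second} uses Villadsen's second construction (\cite{V2}), and the idea, taken from \cite{ELN2}, of restricting to the set where finitely many operators are block diagonal.

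Section 2 contains three lemmas on homotopies. Theorems \ref{main} and \ref{second} are proved in Sections 3 and 4. Section 5 returns to Toms's example and records what remains open.

\section{Preliminaries}

Homomorphisms and representations are unital and preserve adjoints. A \emph{path} of homomorphisms is a point-norm continuous family, indexed by $[0,1]$ unless we say otherwise. We write $a\approx_\eps b$ for $\|a-b\|\le\eps$, $\mathrm{Her}(a)$ for the hereditary subalgebra generated by a positive element $a$, and $\precsim$ for Cuntz subequivalence. For a tracial state $\tau$, put $d_\tau(a)=\lim_n\tau(a^{1/n})$.

The Cuntz semigroup is \emph{almost unperforated} if $(n+1)x\le ny$ implies $x\le y$. By \cite{R4}, this holds for $\Z$-stable algebras. Moreover, a stably finite classifiable algebra has stable rank one and strict comparison: $a\precsim b$ whenever $d_\tau(a)<d_\tau(b)$ for all tracial states $\tau$.

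Our first lemma says that a homotopy confined to a small part of an algebra is approximately inner, provided that the rest contains enough copies of a fixed finite-dimensional representation.

\begin{lms}\label{absorb}
Let $C$ be a unital nuclear C$^*$-algebra with a separating family $\mathcal R$ of finite-dimensional representations. Let $F=F^*\subseteq C$ be finite and let $\eps>0$. There is a finite direct sum $\sigma:C\to\M_d$ of members of $\mathcal R$, with $\|\sigma(f)\|\ge\|f\|-\eps$ for $f\in F$, which has the following property.

Let $B\subseteq E$ be a unital inclusion and $\alpha_s:C\to E$ a path. Let $N$ be such that $\alpha_s(f)\approx_\eps\alpha_{s'}(f)$ for $f\in F$ and $|s-s'|\le1/N$. Suppose that there are a positive contraction $e\in B$ commuting with every $\alpha_s(C)$, a C$^*$-subalgebra $J\subseteq B$, and a row $w\in\M_{1,Nd}(B)$ such that
\begin{enumerate}
\item[(a)] $e$ acts as a unit on $J$, $\alpha_1(C)J\subseteq J$, and $\alpha_s(a)-\alpha_1(a)\in J$ for all $s$ and all $a\in C$;
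\item[(b)] $ew=0$, $w^*w=e\otimes1_{Nd}$, and $\alpha_1(f)w\approx_\eps w\,\sigma(f)^{\oplus N}$ for $f\in F$.
\end{enumerate}
Then there is a continuous path of unitaries $U_s\in B$ with $U_1=1$ and
\[
U_s\alpha_s(f)U_s^*\approx_{14\eps}\alpha_1(f),\qquad f\in F,\ s\in[0,1].
\]
\end{lms}

\begin{proof}
Approximate $\mathrm{id}_C$ by a composition of unital completely positive maps $C\to\M_k\to C$. Since $\mathcal R$ is separating, the first map is a pointwise limit of compressions of finite direct sums of members of $\mathcal R$. The second has the form $x\mapsto z^*(x\otimes1_k)z$ for an isometry $z\in\M_{k^2,1}(C)$. We obtain a finite sum $\sigma:C\to\M_d$ and an isometry $v\in\M_{d,1}(C)$ such that $v^*\sigma(a)v$ is as close as we like to $a$, for $a=f$ and $a=f^*f$ with $f\in F$. Expanding $(\sigma(f)v-vf)^*(\sigma(f)v-vf)$, we see that we may arrange
\[
\sigma(f)v\approx_\eps vf,\qquad f\in F.
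\]
This gives the norm estimate.

The next computation will be used twice. Let $\Lambda$ be a contraction and $u$ a unitary, and put $U=1+\Lambda(u-1)\Lambda^*$. If
\[
\Lambda^*a\approx_\eps x\Lambda^*,\qquad a'\Lambda\approx_\eps\Lambda x',\qquad a-a'=\Lambda(x-x')\Lambda^*,
\]
then
\begin{equation}\label{calc}
Ua-a'U\approx_{4\eps}\Lambda(ux-x'u)\Lambda^*.
\end{equation}

Fix $f\in F$, and put $X_s=\alpha_s(f)\oplus\sigma(f)^{\oplus N}$ and $s_i=s+i(1-s)/N$ for $0\le i\le N$. Consider the isometry
\[
V_s=\diag\bigl(1,\alpha_{s_1}(v),\dots,\alpha_{s_N}(v)\bigr).
\]
Let $S\in\M_{N+1}$ be the cyclic shift $i\mapsto i+1$, and let $y_s$ be the unitary $1+V_s(S-1)V_s^*$. Apply \eqref{calc} with $\Lambda=V_s$, $u=S$, $a=X_s$, $a'=X_1$ and
\begin{align*}
x&=\diag(\alpha_{s_0}(f),\alpha_{s_1}(f),\dots,\alpha_{s_N}(f)),\\
x'&=\diag(\alpha_{s_N}(f),\alpha_{s_1}(f),\dots,\alpha_{s_N}(f)).
\end{align*}
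Since $Sx\approx_\eps x'S$, we get $y_sX_s\approx_{5\eps}X_1y_s$. Hence $u_s=y_1^*y_s$ satisfies $u_1=1$ and $u_sX_s\approx_{10\eps}X_1u_s$. By (a), $J$ is an ideal of $\alpha_1(C)+J$ modulo which $y_s$ is constant. Thus $u_s-1$ has entries in $J$.

Now put $\Lambda=(e^{1/2},w)$. Then $\Lambda^*\Lambda=e\otimes1_{1+Nd}$, so $x\mapsto\Lambda x\Lambda^*$ is multiplicative on $\M_{1+Nd}(J)$, and $U_s=1+\Lambda(u_s-1)\Lambda^*$ is a unitary in $B$. As $Jw=0$, we have $\alpha_s(f)w=\alpha_1(f)w$. So \eqref{calc} applies with $a=\alpha_s(f)$, $a'=\alpha_1(f)$, $x=X_s$ and $x'=X_1$, and gives the conclusion.
\end{proof}

We shall apply the lemma to two-parameter families $\alpha_s^t:C\to E$ for which $e$, $J$, $w$ and the differences $\alpha_s^t-\alpha_1^t$ do not depend on $t$. Replacing $E$ by $\C([0,1],E)$ and then putting $s=t$, we obtain
\begin{equation}\label{two}
U_t\alpha_t^t(f)U_t^*\approx_{14\eps}\alpha_1^t(f),\qquad f\in F.
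\end{equation}

\begin{lms}\label{limit}
Let $A=\overline{\bigcup_{n\ge0} A_n}$ and $B=\overline{\bigcup_{n\ge0} B_n}$, where $B_n\subseteq A_n$ are increasing sequences of unital subalgebras. Let $F_n\subseteq A_n$ be increasing finite sets with dense union in $A$. Suppose that there are paths $\psi_n^t:A_n\to A$ and continuous paths of unitaries $U_n^t\in B$ such that $\psi_n^1$ is the inclusion, $\psi_n^0(A_n)\subseteq B$, $\psi_n^t(B_n)\subseteq B$, $U_n^1=1$, and
\[
U_n^t\psi_n^t(f)(U_n^t)^*\approx_{15\cdot2^{-n}}\psi_{n+1}^t(f),\qquad f\in F_n,\ t\in[0,1].
\]
Then the inclusion $\iota:B\to A$ is a homotopy equivalence.
\end{lms}

\begin{proof}
The maps $\mathrm{Ad}\bigl((U_0^t)^*\cdots(U_{n-1}^t)^*\bigr)\circ\psi_n^t$ converge at each point of $\bigcup F_n$, uniformly in $t$. Being contractive, they do so at each point of $\bigcup A_n$, and the limit extends to a path $H_t:A\to A$. We have $H_1=\mathrm{id}_A$, $H_0(A)\subseteq B$ and $H_t(B)\subseteq B$. So $H_t$ joins $\iota\circ H_0$ to $\mathrm{id}_A$, and $H_t|_B$ joins $H_0\circ\iota$ to $\mathrm{id}_B$.
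\end{proof}

By a \emph{cell algebra} we mean an algebra obtained from $0$ by finitely many pullbacks
\[
C\ \leadsto\ C\oplus_{\C(\partial D,\M_r)}\C(D,\M_r),
\]
where $D$ is a closed ball of dimension $\ge0$ and the attaching map is unital. Every irreducible representation of a cell algebra is equivalent to evaluation at a point of $D\setminus\partial D$ for one of its cells $D$. The tensor product of a cell algebra with a prime dimension drop algebra is again a cell algebra: start from the two end fibres and attach the cells $D\times[0,1]$ in order.

We use the following consequence of the classification theorem and the range of invariant theorem: \emph{every stably finite classifiable C$^*$-algebra is the closure of an increasing union of unital cell subalgebras.} Indeed, the models of \cite{E} and \cite[Section 13]{GLN} (see also \cite{Li}) are limits of algebras obtained by attaching intervals to direct sums of algebras $p\M_r(\C(X))p$, with $X$ a finite CW complex.

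\begin{lms}\label{lift}
Let $C$ be a cell algebra, $\pi$ an irreducible representation of $C$, and $r:E\to C$ a homomorphism. Let $\rho_t$ be a path of representations of $E$ with $\rho_0=\pi\circ r$, which is constant on a finite set $G\subseteq E$. For each $\eps>0$ there is a path $\beta_t:E\to C$ with $\beta_0=r$, $\pi\circ\beta_t=\rho_t$, and $\beta_t(g)\approx_\eps r(g)$ for $g\in G$.
\end{lms}

\begin{proof}
We may take $\pi$ to be evaluation at a point $x_0$. We define $\beta_t$ one cell at a time. For a cell $D$, let $Y$ be $\partial D$, together with $x_0$ if this is the cell containing $x_0$. The map $r$, the path on the earlier cells, and $\rho_t$ prescribe a continuous family of representations of $E$ over $(D\times\{0\})\cup(Y\times[0,1])$. Extend it by composing with a retraction of $D\times[0,1]$ onto this set. Using a thin collar of $\partial D$ and a small ball about $x_0$, we can make the retraction move the first coordinate as little as we like. The error on $G$ then increases by an arbitrarily small amount at each of the finitely many cells.
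\end{proof}

\section{The proof of Theorem 1.1}

Write $\Z=\overline{\bigcup I_k}$ with $I_k$ an increasing sequence of prime dimension drop algebras (\cite{JS}). As $B\cong B\otimes\Z^{\otimes\infty}$, we have $B=\overline{\bigcup C_k}$, where $C_0=\mathbb C$ and the $C_k=C_k'\otimes I_k^{\otimes k}$ are increasing cell algebras.

Call a self-adjoint element $h$ \emph{admissible} for $C_k$ if it has spectrum $[0,3]$ and lies in one of the algebras $I_l$ in the $(k+1)$-st copy of $\Z$. Let $\mu$ be its distribution under the trace of $\Z$. Then
\[
\C^*(C_k,h)=\C([0,3],C_k),\qquad\tau(b\,g(h))=\tau(b)\int g\,d\mu
\]
for $b\in C_k$, $g\in\C([0,3])$ and every tracial state $\tau$ of $B$. We can choose $h$ so that $\mu$ is weakly as close as we like to Lebesgue measure on $[2,3]$. To see this, recall that $\Z$ has a positive contraction with Lebesgue distribution (\cite[Theorem 2.1]{R4}). Apply a suitable homeomorphism $[0,1]\to[0,3]$ to it, approximate the result in some $I_l$, and rescale slightly. The spectrum is an interval because $I_l$ has no non-trivial projections.

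\subsection*{The inductive system}
We construct separable subhomogeneous algebras $A_n$, unital subalgebras $B_n$ taken from the sequence $(C_k)$, and paths $c_n^t:A_n\to A_n$ such that
\[
c_n^1=\mathrm{id},\qquad c_n^sc_n^t=c_n^{st},\qquad c_n^t|_{B_n}=\mathrm{id},\qquad c_n^0(A_n)=B_n.
\]
We also require that the family $\mathcal R_n$ of representations of $A_n$ whose restriction to $B_n$ is irreducible be separating. To start, let $W$ be the cone over $S^2\times S^2$, and put
\[
A_0=\C(W),\qquad B_0=\mathbb C,\qquad c_0^t(f)(x)=f(tx).
\]

Suppose that $A_n$ and the connecting maps $\phi_j:A_j\to A_{j+1}$, $j<n$, have been constructed, with $\phi_j(B_j)\subseteq B_{j+1}$. We fix a dense sequence in each algebra as it appears. Choose a finite set $F_n=F_n^*\subseteq A_n$ containing $\phi_{n-1}(F_{n-1})$ and the images of the first $n$ terms of the sequences in $A_0,\dots,A_n$. Choose $G_n\subseteq B_n$ in the same way, using both the maps $\phi_j$ and the inclusions $B_j\subseteq B_{j+1}$.

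Let $\sigma_n=\bigoplus_\rho\rho$ be given by Lemma \ref{absorb} for $(A_n,\mathcal R_n,F_n,2^{-n})$, its summands $\rho\in\mathcal R_n$ being listed with repetition. For each $\rho$, apply Lemma \ref{lift} to $r=c_n^0$, $\pi=\rho|_{B_n}$, $\rho_t=\rho\circ c_n^t$ and $G=G_n$. Run out and back along each of the resulting paths in turn. This gives a path $\Phi_{n,\lambda}:A_n\to B_n$, $\lambda\in[0,1]$, and distinct points $\lambda_\rho\in(0,1)$, such that
\begin{equation}\label{path}
\Phi_{n,1}=c_n^0,\qquad \rho\circ\Phi_{n,\lambda_\rho}=\rho,\qquad\Phi_{n,\lambda}(g)\approx_{2^{-n}}g\quad(g\in G_n).
\end{equation}
Continue the path by putting
\[
\Phi_{n,\lambda}=c_n^{\lambda-1}\quad(1\le\lambda\le2),\qquad\Phi_{n,\lambda}=\mathrm{id}\quad(2\le\lambda\le3).
\]
We obtain a homomorphism $\Phi_n:A_n\to\C([0,3],A_n)$.

Let $h_n$ be admissible for $B_n$, and use it to regard $\C([0,3],B_n)$ as a subalgebra of $C_k$ for large $k$. Both $h_n$ and $k$ will be specified below. Form the full amalgamated free product
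\[
P_k=C_k*_{\C([0,3],B_n)}\C([0,3],A_n).
\]
Put $B_{n+1}=C_k$, and let $A_{n+1}$ be the quotient of $P_k$ by the common kernel of those representations which are irreducible on $C_k$. Then $A_{n+1}$ is separable and subhomogeneous, and $\mathcal R_{n+1}$ is separating. The endomorphisms $\mathrm{id}*c_n^t$ of $P_k$ fix $C_k$, so they descend to a path $c_{n+1}^t$ on $A_{n+1}$. Since $\mathrm{id}*c_n^0$ retracts $P_k$ onto $C_k$, the algebra $B_{n+1}$ embeds in $A_{n+1}$, and $c_{n+1}^t$ has the required properties.

Let $\phi_n$ be $\Phi_n$ followed by the canonical map $\C([0,3],A_n)\to A_{n+1}$. Then $\phi_n(B_n)\subseteq B_{n+1}$, and $h_n$ commutes with $\phi_n(A_n)$.

The map $\phi_n$ is injective. Indeed, let $\rho\in\mathcal R_n$. The irreducible representation $\rho\circ\mathrm{ev}_3$ of $\C([0,3],B_n)$ is a summand of the restriction of an irreducible representation of $C_k$. Extend this restriction to $\C([0,3],A_n)$ by $\rho\circ\mathrm{ev}_3$ on that summand, and by means of $c_n^0$ on its complement. This gives a representation of $A_{n+1}$ whose composition with $\phi_n$ contains $\rho$.

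\subsection*{The choice of $h_n$ and $k$}
Put $\psi_j^t=c_{j+1}^t\circ\phi_j:A_j\to A_{j+1}$.

\begin{lms}\label{choice}
We can choose $h_n$ so that the following hold for all sufficiently large $k$.
\begin{enumerate}
\item[(i)] Under every tracial state of $B_{n+1}$, the distribution of $h_n$ gives mass less than $2^{-n-3}$ to $[0,2]$, and mass less than $2/(n+1)$ to every closed interval of length $1/(n+1)$.
\item[(ii)] If $n\ge1$ and $\eps=2^{-(n-1)}$, there is a continuous path of unitaries $U^t\in B_{n+1}$ with $U^1=1$ and
\[
U^t\phi_n(\psi_{n-1}^t(f))(U^t)^*\approx_{15\eps}\psi_n^t(\phi_{n-1}(f)),\qquad f\in F_{n-1}.
\]
\end{enumerate}
\end{lms}

\begin{proof}
The inequalities in (i) hold for $\mu$ if it is close enough to Lebesgue measure on $[2,3]$. They then hold for all tracial states of $C_k$ when $k$ is large, since a limit point of tracial states of the $C_k$ is a tracial state of $B$. We show that (ii) also holds if $\mu([0,2])$ is small enough and $k$ is large enough.

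Write $\psi^t=\psi_{n-1}^t$, and let $d$ be the dimension of $\sigma_{n-1}$. Choose $N$ so that $\psi^s(f)\approx_\eps\psi^{s'}(f)$ for $f\in F_{n-1}$ and $|s-s'|\le1/N$.

We first locate a copy of $\sigma_{n-1}$ in $B_n$. Let $T=\C_0((0,1),B_{n-1})\subseteq B_n$, embedded by means of $h_{n-1}$. We have $\phi_{n-1}(A_{n-1})T\subseteq T$, and $c_n^t$ fixes $T$. Hence
\[
\psi^t(a)x=\phi_{n-1}(a)x,\qquad a\in A_{n-1},\ x\in T.
\]
For the summands $\rho$ of $\sigma_{n-1}$, choose disjoint open intervals about the points $\lambda_\rho$, and let $T_\rho$ be the corresponding ideals of $T$. Fix $\rho$, of dimension $d_\rho$. The map $\Pi(x)=\rho(x(\lambda_\rho))$ takes $T_\rho$ onto $\M_{d_\rho}$, and by \eqref{path}
\[
\Pi(\phi_{n-1}(a)x)=\rho(a)\Pi(x).
\]
The cone over $\M_{d_\rho}$ is projective (\cite{Lo}). So the row of matrix units $(e_{11},e_{21},\dots,e_{d_\rho1})$ lifts to a row $x_\rho=(x_{\rho,i})$ over $T_\rho$ with
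\begin{equation}\label{row}
x_\rho^*x_\rho=z_\rho\otimes1_{d_\rho},\qquad z_\rho\ge0,\quad\|z_\rho\|=1.
\end{equation}
The entries of $\phi_{n-1}(f)x_\rho-x_\rho\rho(f)$ lie in $\ker\Pi$. Multiply each $x_{\rho,i}$ on the right by $1-u$, with $u$ far out in an approximate unit of $\ker\Pi$. This preserves \eqref{row}, with a new $z_\rho$, and arranges that
\begin{equation}\label{excise}
\psi^t(f)x_\rho\approx_{\eps/(2d)}x_\rho\rho(f),\qquad f\in F_{n-1},\ t\in[0,1].
\end{equation}

Nothing so far depends on $h_n$. As $B$ is simple, the numbers $d_\tau((z_\rho-\frac14)_+)$ are bounded below by a positive constant, for $\tau$ a tracial state of $B$. If $\mu([0,2])$ is small enough, strict comparison therefore gives
\[
(2-h_n)_+\otimes1_N\precsim b_\rho:=(z_\rho-\tfrac14)_+(h_n-2)_+
\]
in $B$, for every $\rho$. Let $e$ be a function of $h_n$, with values in $[0,1]$, which is $1$ on $[0,1]$ and $0$ on $[\frac32,3]$. By the subequivalence just obtained, there is a row $y_\rho'$ of length $N$, with entries in $\overline{b_\rho B}$, such that $y_\rho'^*y_\rho'=e\otimes1_N$. Put $y_\rho=\max(z_\rho,\frac14)^{-1/2}y_\rho'$. Then
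\[
\|y_\rho\|\le2,\qquad y_\rho^*z_\rho y_\rho=e\otimes1_N.
\]
Let $w\in\M_{1,Nd}(B)$ be the row with entries $x_{\rho,i}y_{\rho,l}$. Then $w^*w=e\otimes1_{Nd}$. Since $h_n$ commutes with $B_n$, the entries of $w$ lie in $\overline{(h_n-2)_+B}$, and so $ew=0$.

We now work in $P=\varinjlim P_k$, which contains $B$. For $a\in A_{n-1}$, let $\alpha_s^t(a)\in P$ be the image of the function
\[
\lambda\longmapsto\begin{cases}\Phi_{n,\lambda}(\psi^s(a)),&0\le\lambda\le1,\\ \Phi_{n,\lambda}(\psi^t(a)),&1\le\lambda\le3.\end{cases}
\]
The two formulas agree at $\lambda=1$ because $c_n^0c_n^s=c_n^0$. The element $e$ commutes with every $\alpha_s^t(a)$, and condition (a) of Lemma \ref{absorb} holds with $J=\C_0([0,1),B_n)\subseteq B$. On $[2,3]$ the function above is constant with value $\psi^t(a)$, so $\alpha_s^t(a)w=\psi^t(a)w$. Condition (b) now follows from \eqref{excise}, as there are at most $d$ summands $\rho$. Thus \eqref{two} holds in $P$ for a path of unitaries in $B$.

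Perturb this path into some $C_k$, keeping its value $1$ at $t=1$. For large $k$, the estimate then holds in $P_k$ with $15\eps$ in place of $14\eps$, uniformly in $t$, and hence it holds in $A_{n+1}$. There $\alpha_t^t=\phi_n\circ\psi_{n-1}^t$. Moreover $c_n^t\Phi_{n,\lambda}$ equals $\Phi_{n,\lambda}$ for $\lambda\le1$ and equals $\Phi_{n,\lambda}c_n^t$ for $\lambda\ge1$. Hence $\alpha_1^t=c_{n+1}^t\circ\phi_n\circ\phi_{n-1}=\psi_n^t\circ\phi_{n-1}$, and (ii) follows.
\end{proof}

Make these choices at every stage, with $k$ tending to infinity, and put $A=\varinjlim(A_n,\phi_n)$. By \eqref{path}, $\phi_n$ is within $2^{-n}$ of the inclusion $B_n\subseteq B_{n+1}$ on $G_n$. Elliott's approximate intertwining (\cite[Section 2.3]{R5}) then gives $\varinjlim(B_n,\phi_n)\cong B$. From now on $B$ denotes this subalgebra of $A$, and we suppress the maps $\phi_n$.

Lemmas \ref{choice}(ii) and \ref{limit} show that $B\to A$ is a homotopy equivalence. This is part (i) of the theorem.

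\subsection*{Simplicity}
Let $0\ne a\in(A_m)_+$. By the norm estimate in Lemma \ref{absorb}, $\sigma_n(a)\ne0$ for some $n\ge m$. By \eqref{path}, $\Phi_{n,\lambda}(a)\ne0$ for some $\lambda\in(0,1)$. Hence there is a positive $\chi\in\C_0((0,1))$ with
\begin{equation}\label{meet}
0\ne a\,\chi(h_n)\in B_{n+1}.
\end{equation}
A non-zero closed ideal of $A$ meets some $A_m$. It therefore meets the simple unital subalgebra $B$, and so is all of $A$.

\subsection*{Perforation}

\begin{lms}\label{free}
Let $\pi$ be a $q$-dimensional representation of $B_n$. There are $m\ge3q/4$ and a continuous family $(\pi_x)_{x\in W^m}$ of extensions of $\pi$ to $A_n$ such that, in a fixed basis,
\[
\pi_x(f)=\diag(f(x_1),\dots,f(x_m))\oplus\nu(f),\qquad f\in A_0,
\]
where $\nu$ does not depend on $x$.
\end{lms}

\begin{proof}
We prove this by induction, with the bound $m\ge q\prod_{j<n}(1-2^{-j-3})$. The case $n=0$ is clear. For the inductive step, we may assume that $\pi$ is an irreducible representation of $B_{n+1}$. Its restriction to $\C([0,3],B_n)$ is $\bigoplus_\lambda\pi^\lambda\circ\mathrm{ev}_\lambda$, where $\lambda$ runs over the eigenvalues of $\pi(h_n)$. For $\lambda>2$, extend $\pi^\lambda$ to $A_n$ by the inductive hypothesis, using separate variables for each $\lambda$. For $\lambda\le2$, extend it by $\pi^\lambda\circ c_n^0$.

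Together with $\pi$, these define representations of $P_k$ which are irreducible on $C_k$, and so representations of $A_{n+1}$. They vary continuously, since they do so on generators. As $\Phi_{n,\lambda}=\mathrm{id}$ for $\lambda>2$, they have the required form on $A_0$. The bound on $m$ follows from Lemma \ref{choice}(i).
\end{proof}

Let $\xi$ be the Hopf line bundle over $S^2$, and let $\theta_l$ be the trivial bundle of rank $l$. Represent $\theta_1$ and the rank two bundle $\xi\times\xi$ by projections in $\M_4(\C(S^2\times S^2))$, the first of them constant. Multiply them by the radial coordinate of $W$ to obtain positive elements $a,b\in\M_4(A_0)$. A bundle of rank six over a four-dimensional complex contains $\theta_4$, so $4[a]\le3[b]$ in the Cuntz semigroup.

Suppose that $a\precsim b$ in $A$. Then $\|v^*bv-a\|<1$ for some $n$ and some $v\in\M_4(A_n)$. Apply Lemma \ref{free} to any irreducible representation of $B_n$, and restrict to $(S^2\times S^2)^m\subseteq W^m$. There $a$ has a trivial projection of rank $m$ as a direct summand. The range of $b$ is $\xi^{\times2m}\oplus\theta_l$, with $l\le2(q-m)<m$. The map $b^{1/2}v$ is injective on the trivial summand, so
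\[
\xi^{\times2m}\oplus\theta_l\cong\theta_m\oplus\eta
\]
for a bundle $\eta$ of rank $m+l<2m$. But then $0=c_{2m}(\eta)=c_{2m}(\xi^{\times2m})\ne0$. Hence $a\not\precsim b$. This proves (iii), since tensor products with $\Z$ or with a UHF algebra are $\Z$-stable.

\subsection*{Stable rank}
In a finite simple unital C$^*$-algebra, every non-invertible element is a limit of unitary multiples of elements $a$ satisfying $ag=ga=0$ for some positive $g$ of norm one (\cite[Section 3]{R1}). It is enough to approximate such an $a$ by invertibles.

Approximate $a$ and $g$ by $a',g'\in A_m$, with $g'$ positive of norm one. Then $(1-2g')_+a'(1-2g')_+$ is close to $a$ and is orthogonal to $(g'-\frac12)_+$. So we may assume that $a,g\in A_m$. By \eqref{meet}, and because $h_n$ commutes with $A_n$, we may increase $m$ and assume further that $g\in B_m$.

Put $g_0=(g-\frac12)_+$. Choose $n\ge m$ so that $K=n+1$ satisfies $4/K<d_\tau(g_0)$ for every tracial state $\tau$ of $B$. Put $L=3K+1$ and $h=h_n$, and note that $h$ commutes with $a$ and $g$. Choose positive contractions $d_0,\dots,d_{L+1}$ which are functions of $g$, equal to $1$ at $0$ and to $0$ on $[\frac12,1]$, with $d_{i+1}d_i=d_i$. Then $d_ia=ad_i=a$. Define
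\[
p_i=d_i\bigl(\tfrac iK-h\bigr)_+,\qquad q_i=d_{L+1}\bigl(\tfrac{i-1}K-h\bigr)_++g_0.
\]
These are increasing sequences of commuting positive elements of $B$, and $p_i\in\mathrm{Her}((p_{i+1}-\frac1{2K})_+)$. By Lemma \ref{choice}(i),
\[
d_\tau(p_{i+1})\le d_\tau\Bigl(d_{L+1}\bigl(\tfrac{i-1}K-h\bigr)_+\Bigr)+\tfrac4K<d_\tau(q_i).
\]
So $p_{i+1}\precsim q_i$ in $B$, for $1\le i\le L$.

We claim that there is a unitary $u\in B$ with $up_iu^*\in\mathrm{Her}(q_i)$ for $1\le i\le L$, the hereditary subalgebras being taken in $B$. We use the following fact (\cite[Proposition 2.4]{R2}): if $x\precsim y$ in an algebra of stable rank one and $\delta>0$, then a unitary in the unitization conjugates $(x-\delta)_+$ into $\mathrm{Her}(y)$. Applied to $p_{L+1}\precsim q_L$, this settles $i=L$. Suppose that $u$ works for all indices greater than $i$. Apply the fact to $up_{i+1}u^*\precsim q_i$ inside $D=\mathrm{Her}(q_{i+1})$, which has stable rank one. The resulting unitary $v\in D+\mathbb C1$ normalizes $\mathrm{Her}(q_j)$ for every $j>i$, so $vu$ works for $i$ as well. This proves the claim.

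Let $R_i=\overline{p_iA}$. Then $uR_i\subseteq\overline{q_iA}$ and $aq_i=p_{i-1}a$, so $auR_i\subseteq R_{i-1}$. Also $aA\subseteq R_L$ and $R_0=0$. Hence $au$ is nilpotent, and $a=(au)u^*$ is a limit of invertibles. Thus $A$ has stable rank one.

\subsection*{The remaining invariants}
Let $(\mathcal D,\mathcal D')=(\Z,\Z)$; or, if $B$ absorbs $\mathcal Q$, let $\mathcal D$ be any UHF algebra and $\mathcal D'=\mathcal Q$. In both cases $B\cong B\otimes\mathcal D'$ and $\mathcal D'\otimes\mathcal D\cong\mathcal D'$. Every unital endomorphism of $\mathcal D'$ is homotopic to the identity (\cite[Theorem 2.2]{DW}), so $B\to B\otimes\mathcal D$ is a homotopy equivalence. By (i), so are $B\to A$ and $B\otimes\mathcal D\to A\otimes\mathcal D$. It follows that $A\to A\otimes\mathcal D$ is a homotopy equivalence.

This map therefore induces isomorphisms of $\K_1$ and of scaled ordered $\K_0$. It also identifies the tracial states, because $\mathcal D$ has a unique trace. So it induces an isomorphism of Elliott invariants. The Hausdorffized algebraic $\K_1$-group is naturally an extension of $\K_1$ by the quotient of $\mathrm{Aff}\,T$ by the closure of the image of $\K_0$ (\cite{Th}). Hence the map induces an isomorphism of these groups too.

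Both $A$ and $A\otimes\mathcal D$ have stable rank one, and so real rank at most one (\cite{BP}). To exclude real rank zero, apply Lemma \ref{free} for each $n$, first with all the $x_i$ at the vertex of $W$ and then with all of them in its base. The two normalized traces agree on $B_n$, and differ by at least $3/4$ on the radial coordinate. In the limit along an ultrafilter we get two distinct tracial states of $A$ which agree on $B$, and hence on $\K_0(A)$. So projections do not separate traces in $A$ or in $A\otimes\mathcal D$, and both have real rank one. This completes the proof of (ii). \qed

\section{The proof of Theorem 1.2}

The algebra will carry a mod $3$ cohomology class on its space of extreme traces, and this class changes sign on passing to the opposite algebra. We choose the space so that the sign can be reversed by a homotopy equivalence but not by a homeomorphism.

\subsection*{The inductive system}
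Let $\Sigma$ be the boundary of a tetrahedron, identified also with $\mathbb{CP}^1$ and with the unit sphere of $\mathbb R^3$. Form a polyhedron $\Gamma$ by attaching a cone to each of the four faces, and then attaching $i$ arcs, each by one end, to the vertex of the $i$-th cone. Shrinking the arcs and then flattening the cones gives a deformation $r_t:\Gamma\to\Gamma$ which fixes $\Sigma$, with $r_1=\mathrm{id}$, $r_0(\Gamma)=\Sigma$ and $r_0r_t=r_0$.

For natural numbers $m_j$ to be specified, and $0\le n\le\infty$, put
\[
Y_n=\prod_{1\le j\le n}\mathbb{CP}^{m_j},\qquad X_n=(\Sigma\times Y_n)\cup(\Gamma\times\{o\}),
\]
where $o$ is a base point. Extend $r_t$ to $X_n$ by the identity on $\Sigma\times Y_n$. Let $\zeta:X_n\to\Sigma$ be $r_0$ followed by the coordinate projection. Let $L_0$ and $L_j$ be the hyperplane bundles over $\Sigma$ and $\mathbb{CP}^{m_j}$. We suppress pullbacks along $r_0$ and along coordinate projections.

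Put $E_0=L_0\oplus\theta_2$. Given a bundle $E_n$ of rank $k_n$, let $A_n$ be the algebra of sections of $\End(E_n)$ over $X_n$. For a finite list $S_n$ of points of $X_n$ and a natural number $M_n$, define
\begin{align*}
E_{n+1}&=E_n\oplus\Bigl(E_n^{\oplus M_n}\oplus\bigoplus_{y\in S_n}E_{n,y}\Bigr)\otimes L_{n+1},\\
\phi_n(f)&=f\oplus\Bigl(f^{\oplus M_n}\oplus\bigoplus_{y\in S_n}f(y)\Bigr)\otimes1.
\end{align*}
Every $E_n$ is pulled back from $\Sigma\times Y_n$, so $c_n^t(f)=f\circ r_t$ defines a path of endomorphisms of $A_n$. It fixes $B_n=c_n^0(A_n)$, and $\phi_n(B_n)\subseteq B_{n+1}$. Put $\psi_n^t=c_{n+1}^t\circ\phi_n$. Let $\kappa$ be complex conjugation on $\Sigma\times Y_n$.

At stage $n$ we choose $F_n$ as in Section 3. We take $\sigma_n$ from Lemma \ref{absorb}, for $F_n$, the tolerance $2^{-n}$ and the family of point evaluations. We then make the following choices, in order.
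\begin{enumerate}
\item[(1)] The list $S_n$ contains the points of $\sigma_n$ with their multiplicities, and $r_0(S_n)$ is invariant under $\kappa$ as a list. (Add the point $\kappa(r_0(y))$ for each point $y$ of $\sigma_n$.)
\item[(2)] The number $M_n$ is divisible by $3$, and
\[
\eps_n:=\frac{|S_n|}{1+M_n+|S_n|}\le\frac{2^{-n}}{200}.
\]
If $n\ge1$, then also $M_n\ge N(m_n+1)k_n|S_n|$. Here $N$ is such that $\psi_{n-1}^s$ and $\psi_{n-1}^{s'}$ are within $2^{-(n-1)}$ on $F_{n-1}$ for $|s-s'|\le1/N$.
\item[(3)] $m_{n+1}=g_nk_{n+1}^2$, where $g_n\ge g_{n-1}$ and $A_n$ is generated by $g_n$ self-adjoint elements. Such a number exists because $X_n$ is a finite complex.
\end{enumerate}
Let $A=\varinjlim(A_n,\phi_n)$ and $B=\varinjlim(B_n,\phi_n)$. If $a\in A_m$ is non-zero, then $\sigma_n(a)\ne0$ for some $n$, and so the image of $a$ in $A_{n+1}$ vanishes nowhere. Hence $A$ is simple.

Each $k_n$ is divisible by $3$, as is each $M_n$. Writing $u$ for the class $c_1(L_0)\in H^2(\Sigma;\mathbb Z/3)$, we get by induction
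\begin{equation}\label{c1}
c_1(E_n)=\zeta^*u\quad\text{in }H^2(X_n;\mathbb Z/3).
\end{equation}

\subsection*{Homotopy equivalence}
Let $e\in B_{n+1}$ be the projection onto the point evaluation summands of $\phi_n$. Its range is a sum of $k_n|S_n|$ copies of $L_{n+1}$. For $n\ge1$ and $a\in A_{n-1}$, put
\[
\alpha_s^t(a)=e\,\phi_n(\psi_{n-1}^s(a))+(1-e)\,\phi_n(\psi_{n-1}^t(a)).
\]
Then $\alpha_t^t=\phi_n\circ\psi_{n-1}^t$ and $\alpha_1^t=\psi_n^t\circ\phi_{n-1}$. Condition (a) of Lemma \ref{absorb} holds with $J=eB_{n+1}e$.

The map $\psi_{n-1}^t$ contains the summand $\sigma_{n-1}\otimes1_{L_n}$, independently of $t$. So $\alpha_1^t$ contains, orthogonally to $e$, the summand $\sigma_{n-1}\otimes1$ with multiplicity bundle $L_n^{\oplus M_n}\otimes L_{n+1}$. The homogeneous coordinates give a nowhere vanishing section of $L_n^{\oplus(m_n+1)}$. By (2), the multiplicity bundle therefore contains $N$ orthogonal copies of the range of $e$. The corresponding partial isometries in $B_{n+1}$ form a row $w$ satisfying condition (b), with no error. By \eqref{two} and Lemma \ref{limit}, $B\to A$ is a homotopy equivalence.

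The map $\kappa$ lifts to a conjugate-linear isometry of each $L_j$, and hence of $E_0$. By (1), these lifts extend recursively to the bundles $E_n$ over $\Sigma\times Y_n$, permuting the point evaluation summands. They induce compatible conjugate-linear $*$-automorphisms of the $B_n$, so $B\cong B^{\op}$. Thus
\[
A\simeq B\cong B^{\op}\simeq A^{\op}.
\]

\subsection*{Traces}
Identify the tracial states of $A_n$ with the probability measures on $X_n$. Let $\mu_n$ be the uniform measure on the list $S_n$. A tracial state of $A$ is then a sequence $(\nu_n)$ with
\[
\nu_n=(1-\eps_n)\nu_{n+1}+\eps_n\mu_n,
\]
where measures are pushed forward along the coordinate projections. Put
\[
\gamma_n=\prod_{j\ge n}(1-\eps_j),\qquad\beta_n=\sum_{j\ge n}\eps_j\Bigl(\prod_{n\le i<j}(1-\eps_i)\Bigr)\mu_j.
\]
Then $\beta_n$ is a measure on $X_n$ of mass $1-\gamma_n$. Iterating the recursion gives $\nu_n\ge\beta_n$, and the probability measures $(\nu_n-\beta_n)/\gamma_n$ are compatible. Conversely, every compatible sequence arises in this way.

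So the trace simplex of $A$ is the simplex of probability measures on $X_\infty$. The extreme trace corresponding to $z\in X_\infty$ is given on $\bigcup A_n$ by
\begin{equation}\label{trace}
\tau_z(a)=\lim_{n\to\infty}\mathrm{tr}\,a(z_n),
\end{equation}
where $z_n$ is the image of $z$ in $X_n$ and $\mathrm{tr}$ is the normalized trace. The convergence is uniform in $z$. Regard the three coordinates of $\zeta$ as central elements of $A_0$. Since $\sum\eps_n\le1/100$, we have in $\mathbb R^3$
\begin{equation}\label{close}
|\mathrm{tr}\,\zeta(x)-\zeta(x)|\le\tfrac1{50}\quad(x\in X_n),\qquad|\tau_z(\zeta)-\zeta(z)|\le\tfrac1{50}.
\end{equation}
Here $\mathrm{tr}\,\zeta(x)$ denotes the normalized trace at $x$ of the image of $\zeta$ in $A_n$.

We identify $A^{\op}$ with the algebra $\bar A$ built in the same way from the conjugate bundles $\bar E_n$. Its extreme traces $\bar\tau_z$ have the same description.

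\subsection*{Non-isomorphism}
Suppose that $\alpha:A\to\bar A$ is an isomorphism. There is then a homeomorphism $h$ of $X_\infty$ with $\bar\tau_z\circ\alpha=\tau_{h(z)}$.

The points of $X_\infty$ with a finite-dimensional neighbourhood form the set $(\Gamma\setminus\Sigma)\times\{o\}$. This set has four components. The $i$-th has exactly $i$ free ends of arcs, and its boundary is the $i$-th face of $\Sigma\times\{o\}$. So $h$ maps each face to itself. Moving along straight lines within the faces, we see that
\begin{equation}\label{deg}
h|_{\Sigma\times\{o\}}\text{ is homotopic to the identity of }\Sigma\times\{o\}.
\end{equation}

Each $\bar E_j$ is the first summand of $\bar E_{j+1}$, compatibly with the connecting maps. So for $z\in\Sigma\times Y_\infty$, the algebra $\bar A$ acts on the Hilbert space completion of $\bigcup_j\bar E_{j,z}$. The matrix blocks of an element depend continuously on $z$. Let $\Psi_{n,z}(b)$ be the compression of $b\in\bar A$ to $\bar E_{n,z}$. For $b\in\bar A_n$ this is $b(z_n)$. By \eqref{trace} and density,
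\begin{equation}\label{unif}
\mathrm{tr}\,\Psi_{n,z}(b)\longrightarrow\bar\tau_z(b)\quad\text{uniformly in }z,\qquad b\in\bar A.
\end{equation}
Let $Z_n\subseteq\Sigma\times Y_\infty$ be the compact set of points $z$ at which $\bar E_{n,z}$ is invariant under $\alpha(A_n)$. We use \v Cech cohomology with coefficients in $\mathbb Z/3$.

\begin{lms}\label{zero}
The projection $Z_n\to\Sigma\times Y_n$ induces an injection in cohomology.
\end{lms}

\begin{proof}
Take $g_n$ self-adjoint generators of $A_n$. For $j\ge n$, the blocks of their images which map $\bar E_n$ to $\bar E_{j+1}\ominus\bar E_j$ form a section $s_j$, over $\Sigma\times Y_\infty$, of a bundle $V_j\otimes\bar L_{j+1}$. Here $V_j$ is pulled back from $\Sigma\times Y_j$ and has rank at most $g_nk_nk_{j+1}\le m_{j+1}$. The set $Z_n$ is the common zero set of the $s_j$.

Suppose that $x\in H^*(\Sigma\times Y_n)$ vanishes on $Z_n$. By continuity of \v Cech cohomology, it vanishes on the zero set of $s=(s_n,\dots,s_{l-1})$ for some $l>n$. Embed $\Sigma\times Y_l$ in $\Sigma\times Y_\infty$ using the base point. Then $x$ vanishes on an open neighbourhood of the zero set of $s$ in $\Sigma\times Y_l$. The Euler class of the bundle of which $s$ is a section vanishes on the complement of that zero set. Hence
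\[
x\cdot\prod_{n\le j<l}e(V_j\otimes\bar L_{j+1})=0\quad\text{in }H^*(\Sigma\times Y_l).
\]
The $j$-th factor is a monic polynomial in $c_1(\bar L_{j+1})$, of degree at most $m_{j+1}$, with coefficients in $H^*(\Sigma\times Y_j)$. By the K\"unneth formula, multiplication by it maps $H^*(\Sigma\times Y_j)$ injectively into $H^*(\Sigma\times Y_{j+1})$. So $x=0$.
\end{proof}

For $z\in Z_n$, the map $\Psi_{n,z}\circ\alpha$ is a representation of $A_n$ of dimension $k_n$. It is therefore equivalent to evaluation at a unique point $f_n(z)\in X_n$. Restriction to the centre shows that $f_n$ is continuous. The representations give an isomorphism of algebra bundles $\End(f_n^*E_n)\cong\End(\bar E_n)$ over $Z_n$. Hence $\bar E_n\cong f_n^*E_n\otimes\ell$ for a line bundle $\ell$ over $Z_n$. Since $3$ divides $k_n$, \eqref{c1} gives
\[
-\zeta^*u=(\zeta\circ f_n)^*u\quad\text{in }H^2(Z_n).
\]

Apply \eqref{unif} to the images under $\alpha$ of the coordinates of $\zeta$. With \eqref{close}, this shows that $|\zeta(f_n(z))-\zeta(h(z))|<1$ for all $z\in Z_n$, once $n$ is large. So $\zeta\circ f_n$ and $\zeta\circ h$ are homotopic as maps $Z_n\to\Sigma$, and the class
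\[
\zeta^*u+(\zeta\circ h)^*u\in H^2(\Sigma\times Y_\infty)
\]
vanishes on $Z_n$ for all large $n$. By continuity of cohomology, this class is pulled back from $\Sigma\times Y_n$ for all large $n$, so it is zero by Lemma \ref{zero}. But by \eqref{deg}, its restriction to $\Sigma\times\{o\}$ is $2u\ne0$. This contradiction shows that $A\not\cong A^{\op}$.

Finally, any unital C$^*$-algebra and its opposite have the same real and stable ranks. Transposition of matrices identifies their Elliott invariants, their Hausdorffized algebraic $\K_1$-groups, and their Cuntz semigroups with the class of the unit. The homotopy equivalence accounts for the rest of $\mathcal G$. \qed

\section{Some remarks on homotopy and classification}

In Section 3 we chose the connecting maps so that each error is absorbed at once. For Villadsen's first construction the same effect is obtained by passing to a subsequence, so no change to the algebra is needed.

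\begin{props}\label{toms}
Let $A$ be a simple inductive limit of algebras $A_n=\M_{k_n}(\C(X_n))$, where $X_0$ is a cube of positive dimension and $X_{n+1}$ is a Cartesian power of $X_n$. Suppose that the $n$-th connecting map is diagonal, its entries being the coordinate projections together with some point evaluations, and that the proportions of point evaluations have finite sum. Then the inclusion of the UHF algebra $B$ of constant functions in $A$ is a homotopy equivalence.

In particular, the algebra $A$ of \cite[Theorem 1.1]{T1} is homotopy equivalent to $\mathcal Q$, and to $A\otimes\mathcal U$ for every UHF algebra $\mathcal U$.
\end{props}

\begin{proof}
Let $c_n^t(f)(x)=f(tx)$. For $m>n$, let $p_{n,m}\in B$ be the projection onto those summands of $A_n\to A_m$ which are point evaluations. These projections commute with $A_n$ and increase with $m$, and
\[
c_m^t(f)=(1-p_{n,m})c_n^t(f)+p_{n,m}f,\qquad f\in A_n.
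\]
The points of $X_n$ which occur for some $m$ are dense. Otherwise a function supported in a small ball missing them would vanish somewhere on the diagonal of every $X_m$, contrary to simplicity.

Choose finite sets $F_n$ as before. Apply Lemma \ref{absorb} to these point evaluations, $F_n$ and $2^{-n}$, and choose $N$ for the path $c_n^t$. For $m'>m$, put $e=p_{n,m'}-p_{n,m}$, $J=eBe$, and
\[
\alpha_s^t(f)=(1-p_{n,m'})c_n^t(f)+e\,c_n^s(f)+p_{n,m}f.
\]
As $m\to\infty$, the trace of $e$ tends to zero uniformly in $m'$. On the other hand, each summand of $\sigma$ occurs under $p_{n,m}$ with a multiplicity projection whose trace is bounded below. So there is $m(n)$ such that, for $m'>m\ge m(n)$, comparison of projections in $B$ provides a row $w$ satisfying (b). We have $\alpha_t^t=c_m^t|_{A_n}$ and $\alpha_1^t=c_{m'}^t|_{A_n}$. Take $m(n)$ strictly increasing, and apply \eqref{two} and Lemma \ref{limit} with $\psi_n^t=c_{m(n)}^t|_{A_n}$.

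In \cite{T1} the proportion of coordinate projections in the composite maps is bounded away from zero, so the summability hypothesis holds, and $B=\mathcal Q$. The assertion about $A\otimes\mathcal U$ follows as at the end of Section 3.
\end{proof}

Two natural strengthenings are not proved here. The first concerns traces. In Theorem \ref{main}, the map $A\to A\otimes\Z$ is both a homotopy equivalence and an isomorphism on Elliott invariants, but we do not claim that the homotopies preserve traces. Also $A$ has distinct traces which agree on $B$, so we do not obtain $A\otimes\Z\cong B$. We do not know whether a simple, separable, unital, nuclear C$^*$-algebra with stable rank one and a unique trace can be homotopy equivalent to $\Z$ without being isomorphic to it.

The second is a common refinement of our two theorems. The Cuntz semigroup cannot be added to part (ii) of Theorem \ref{main}: a simple, separable, unital, approximately subhomogeneous algebra with the Cuntz semigroup of a $\Z$-stable algebra is itself $\Z$-stable (\cite{W}). This is why Theorem \ref{second} compares $A$ with its opposite. We make no claim about the common stable rank of that pair, and we do not know whether such a pair can lie in the homotopy type of a classifiable algebra.

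\begin{thebibliography}{CGSTW}

\bibitem[BP]{BP} L. G. Brown and G. K. Pedersen, \emph{C$^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991).

\bibitem[CGSTW]{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White, \emph{Classifying $*$-homomorphisms I: unital simple nuclear C$^*$-algebras}, arXiv:2307.06480.

\bibitem[D1]{D1} M. Dadarlat, \emph{Approximately unitarily equivalent morphisms and inductive limit C$^*$-algebras}, K-Theory \textbf{9} (1995).

\bibitem[D2]{D2} M. Dadarlat, \emph{On the approximation of quasidiagonal C$^*$-algebras}, J. Funct. Anal. \textbf{167} (1999).

\bibitem[DE]{DE} M. Dadarlat and S. Eilers, \emph{On the classification of nuclear C$^*$-algebras}, Proc. London Math. Soc. \textbf{85} (2002).

\bibitem[DW]{DW} M. Dadarlat and W. Winter, \emph{On the KK-theory of strongly self-absorbing C$^*$-algebras}, Math. Scand. \textbf{104} (2009).

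\bibitem[E]{E} G. A. Elliott, \emph{An invariant for simple C$^*$-algebras}, Canadian Mathematical Society 1945--1995, Vol. 3, 1996.

\bibitem[EGLN]{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{On the classification of simple amenable C$^*$-algebras with finite decomposition rank, II}, arXiv:1507.03437.

\bibitem[EHT]{EHT} G. A. Elliott, T. M. Ho and A. S. Toms, \emph{A class of simple C$^*$-algebras with stable rank one}, J. Funct. Anal. \textbf{256} (2009).

\bibitem[ELN1]{ELN1} G. A. Elliott, C. G. Li and Z. Niu, \emph{Remarks on Villadsen algebras}, arXiv:2209.10649.

\bibitem[ELN2]{ELN2} G. A. Elliott, C. G. Li and Z. Niu, \emph{A simple separable C$^*$-algebra which is not singly generated}, arXiv:2608.13707.

\bibitem[GLN]{GLN} G. Gong, H. Lin and Z. Niu, \emph{A classification of finite simple amenable $\Z$-stable C$^*$-algebras, I and II}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{42} (2020).

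\bibitem[HP]{HP} I. Hirshberg and N. C. Phillips, \emph{Simple AH algebras with the same Elliott invariant and radius of comparison}, arXiv:2312.11203.

\bibitem[JS]{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless C$^*$-algebra}, Amer. J. Math. \textbf{121} (1999).

\bibitem[Li]{Li} X. Li, \emph{Every classifiable simple C$^*$-algebra has a Cartan subalgebra}, Invent. Math. \textbf{219} (2020).

\bibitem[Lo]{Lo} T. A. Loring, \emph{Lifting solutions to perturbing problems in C$^*$-algebras}, Fields Institute Monographs \textbf{8}, 1997.

\bibitem[M]{M} M. Moradi, \emph{A simple separable nuclear C$^*$-algebra not isomorphic to its opposite}, arXiv:2612.37334.

\bibitem[R1]{R1} M. R{\o}rdam, \emph{On the structure of simple C$^*$-algebras tensored with a UHF-algebra}, J. Funct. Anal. \textbf{100} (1991).

\bibitem[R2]{R2} M. R{\o}rdam, \emph{On the structure of simple C$^*$-algebras tensored with a UHF-algebra, II}, J. Funct. Anal. \textbf{107} (1992).

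\bibitem[R3]{R3} M. R{\o}rdam, \emph{A simple C$^*$-algebra with a finite and an infinite projection}, Acta Math. \textbf{191} (2003).

\bibitem[R4]{R4} M. R{\o}rdam, \emph{The stable and the real rank of $\Z$-absorbing C$^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem[R5]{R5} M. R{\o}rdam, \emph{Classification of nuclear, simple C$^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.

\bibitem[S]{S} C. Schafhauser, \emph{KK-rigidity of simple nuclear C$^*$-algebras}, preprint, 2024.

\bibitem[Th]{Th} K. Thomsen, \emph{Traces, unitary characters and crossed products by $\mathbb Z$}, Publ. Res. Inst. Math. Sci. \textbf{31} (1995).

\bibitem[TWW]{TWW} A. Tikuisis, S. White and W. Winter, \emph{Quasidiagonality of nuclear C$^*$-algebras}, Ann. of Math. \textbf{185} (2017).

\bibitem[T1]{T1} A. S. Toms, \emph{On the classification problem for nuclear C$^*$-algebras}, Ann. of Math. \textbf{167} (2008).

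\bibitem[T2]{T2} A. S. Toms, \emph{Comparison theory and smooth minimal C$^*$-dynamics}, Comm. Math. Phys. \textbf{289} (2009).

\bibitem[V1]{V1} J. Villadsen, \emph{Simple C$^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998).

\bibitem[V2]{V2} J. Villadsen, \emph{On the stable rank of simple C$^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999).

\bibitem[W]{W} W. Winter, \emph{Nuclear dimension and $\Z$-stability of pure C$^*$-algebras}, Invent. Math. \textbf{187} (2012).

\end{thebibliography}

\end{document}
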